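# Logistic regression with total variation regularization in several variables: exact risk and asymptotic normality

Claude

*Autonomous unpublished manuscript*

**Abstract** We consider logistic regression on $d\ge 3$ co-variables, penalized by the total variation in the sense of Hardy and Krause. This estimator is also known as the highly adaptive Lasso. We prove that, at every regression function of bounded variation, its error is asymptotically linear in the noise and equals the noise term of an explicit ridge smoother. The excess risk divided by $n^{-2/3}(\log n)^{(2d-1)/3}$ therefore converges to an explicit constant. The error at a typical point is asymptotically normal with mean zero, in contrast with the one-dimensional case. No smoothness beyond bounded variation and no undersmoothing are needed. We also show that the rate is minimax.

## 1 Introduction

The theory of total variation regularization consists largely of upper bounds on the risk. This paper determines the error itself, to first order, for logistic regression with three or more co-variables.

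Let $(X_i,Y_i)$, $i=1,\dots,n$, be i.i.d., with $X_i\in\mathbb T:=[0,1)^d$ and $Y_i\in\{0,1\}$. With $\psi(z):=\log(1+e^z)$, the log-odds $f^0$ are given by $\mathbb P(Y_i=1|X_i)=\dot\psi(f^0(X_i))$. If $f(x)=\mu_f([0,x])$ for a finite signed measure $\mu_f$ on $\mathbb T$, we define
$$\mathrm{TV}(f):=\|\mu_f\|:=|\mu_f|(\mathbb T).$$
This is $|f(0)|$ plus the Hardy–Krause variation of $f$, which for $d=1$ is the usual total variation. We study any minimizer
$$\hat f\in\arg\min_f\big\{R_n(f)+\lambda \mathrm{TV}(f)\big\},\qquad R_n(f):=\frac1n\sum_{i=1}^n\big(-Y_if(X_i)+\psi(f(X_i))\big).$$
This is a Lasso with the indicators of orthants as dictionary (Benkeser and van der Laan [2016]).

For $d=1$, van de Geer [2020] proves a sharp oracle inequality for logistic loss. For least squares loss, Mammen and van de Geer [1997] give rates and discuss pointwise limits. On monotone stretches the one-dimensional estimator resembles isotonic regression, whose limit law is not normal.

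In higher dimensions, Fang, Guntuboyina and Sen [2021] bound the risk of constrained least squares on a lattice by $n^{-2/3}(\log n)^{(2d-1)/3}$. Their minimax lower bound has a smaller power of the logarithm. For random design and logistic loss, Bibaut and van der Laan [2019] bound the excess risk by $n^{-2/3}(\log n)^{4(d-1)/3}$. Adaptive bounds are in Ortelli and van de Geer [2021]. Van der Laan [2023] obtains asymptotic normality for higher order spline versions of the estimator, under additional smoothness and with undersmoothing. We know of no limit law or exact risk for $\hat f$ itself when $d\ge2$.

The logarithms are tied to the small ball problem for the Brownian sheet (Blei, Gao and Li [2007]). The order of the small ball probability was found by Talagrand [1994] for $d=2$, and recently by Bilyk, Neumayer and Ullrich [2026] for all $d$. Orders of magnitude do not locate a minimizer, and we do not use these results.

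We construct instead a primal and a dual candidate whose values agree to first order. The primal candidate is a version of the multiplicative chaos of Kahane [1985], modified to have a controlled second moment in the spirit of Berestycki [2017]. The dual candidate uses the inequality of Šidák [1967], as is customary for small balls (Dunker et al. [1999]). The nested sets that determine the constant resemble those in the random energy model of Bolthausen and Kistler [2006]. The convexity argument that localizes $\hat f$ is taken from van de Geer [2020].

Section 2 states the linearization and the exact risk (Theorem 2.1), and Section 3 the limit law (Theorem 3.1). Section 4 collects tools. Sections 5 and 6 contain the proofs of the two theorems.

## 2 The exact asymptotic risk

Throughout we assume that $d\ge3$, that $\mathrm{TV}(f^0)<\infty$, and that $X_i$ has a density $p$ bounded away from zero and infinity. The theoretical risk is $R(f):=\mathbb E R_n(f)$, the noise is $\epsilon_i:=Y_i-\dot\psi(f^0(X_i))$, and the information density is $v:=p\,\ddot\psi(f^0)$. For functions, $\|\cdot\|$ is the norm of $L_2(\mathbb T,dx)$. We write the Lebesgue decomposition of $\mu^0:=\mu_{f^0}$ as
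$$\mu^0=m(x)\,dx+\mu^{\rm sing}.$$
For smooth $f^0$ one has $m=Df^0$, where $D:=\partial_1\cdots\partial_d$. Let
$$L:=\tfrac13\log n,\qquad K:=\Big(\frac n{L^{d-2}}\Big)^{1/3},\qquad r_n:=n^{-2/3}L^{(2d-1)/3}=\frac L{K^2}=\frac{KL^{d-1}}n .$$
Note that $\log K\sim L$.

We first define a constant $\kappa$ that depends only on $d$. Let $\Delta:=\{\omega\in[0,1]^d:\sum_i\omega_i=1\}$, with the measure $d\omega=d\omega_1\cdots d\omega_{d-1}$. The volume of $\{\omega\in\Delta:\max\omega\le\alpha\}$ is
$$\Lambda(\alpha)=\frac1{(d-1)!}\sum_{j=0}^d(-1)^j\binom dj(1-j\alpha)_+^{d-1}.$$
Let $\alpha_*$ maximize $\Lambda(\alpha)/(d\alpha-1)$ over $(1/d,1]$, and put
$$\rho(\omega):=\frac d{\Lambda'(\alpha_*\vee\max\omega)},\qquad I:=\int_\Delta\rho^{1/3}d\omega,\qquad \kappa^2:=\frac{I^3}{8\pi^{2d-2}}.$$
For $d=3$ one finds $\alpha_*=2/3$, $I=\frac85\,3^{-2/3}$ and $\kappa=8/(15\sqrt5\,\pi^2)$.

The tuning parameter will be $\lambda\sim\ell r_n$ with $\ell>0$. Define
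$$\sigma(x):=\max\Big\{\frac\kappa\ell,\Big(\frac{\kappa|m(x)|}{v(x)}\Big)^{1/3}\Big\},\qquad b:=v\sigma^2,\qquad m_\ell:=\frac{v\sigma^3}\kappa=\max\Big\{\frac{\kappa^2v}{\ell^3},|m|\Big\}.\tag{2.1}$$

Finally we introduce the linear smoother. For $k\in\mathbb Z^d$ let $e_k(x):=e^{2\pi{\rm i}k^Tx}$ and $|k|_\times:=\prod_i(1\vee|k_i|)$. If all $|k_i|\ge2$, the size and the shape of $k$ are
$$y_k:=|k|_\times/K,\qquad \omega_k:=(\log|k_i|)_{i=1}^d/\log|k|_\times\in\Delta .$$
For a function $\phi(y,\omega)$ we write $\phi(k):=\phi(y_k,\omega_k)$, with $\phi(k):=0$ if some $|k_i|\le1$. For a number $b>0$ let
$$a_b(y,\omega):=\Big[1+(2^{d-2}\pi I\,y/b)^2\rho(\omega)^{-2/3}\Big]^{-1},$$
and define
$$U(x):=\frac1{\sqrt{v(x)}}\sum_ka_{b(x)}(k)\,\zeta_k\,e_k(x),\qquad \zeta_k:=\frac1n\sum_{i=1}^n\frac{\epsilon_i\,e_{-k}(X_i)}{\sqrt{v(X_i)}} .$$

**Theorem 2.1** *Let $\lambda$, possibly data dependent, satisfy $\lambda/r_n\to\ell\in(0,\infty)$ in probability. Then*
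$$\|\hat f-f^0-U\|^2=o_{\mathbb P}(r_n).\tag{2.2}$$
*Moreover, in probability,*
$$\frac{R(\hat f)-R(f^0)}{r_n}\to\frac12\int v\sigma^2dx,\qquad \mathrm{TV}(\hat f)\to\|\mu^{\rm sing}\|+\int m_\ell\,dx.\tag{2.3}$$

If $\rho$ were constant, $a_b$ would be the filter of the quadratic penalty $\int(Df)^2$. Such penalties underlie tensor product splines (Lin [2000]) and the highly adaptive ridge (Schuler et al. [2024]). So the $\ell_1$-penalty treats the noise as a quadratic penalty would. It selects the local bandwidth $b(x)$ by itself, and it has no first order bias.

The singular part $\mu^{\rm sing}$ contains the jumps of $f^0$ and all its interactions of order below $d$. It affects the limiting risk only through $v$. As $\ell\uparrow\infty$, the limiting risk decreases to $\frac12\kappa^{2/3}\int v^{1/3}|m|^{2/3}dx$.

The constrained version of the estimator is covered too.

**Corollary 2.1** *Let $\hat f$ minimize $R_n$ subject to $\mathrm{TV}(f)\le V$, where $V>\mathrm{TV}(f^0)$. Then (2.2) and (2.3) hold, with $\ell$ the unique solution of $\|\mu^{\rm sing}\|+\int m_\ell\,dx=V$.*

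Our construction also gives the minimax rate. The entropy bound behind it is, by the duality in Blei, Gao and Li [2007], the counterpart of the theorem of Bilyk, Neumayer and Ullrich [2026].

**Corollary 2.2** *Fix $V>0$. For $\lambda=\ell r_n$ one has $R(\hat f)-R(f^0)=\mathcal O_{\mathbb P}(r_n)$ uniformly over $\mathrm{TV}(f^0)\le V$. There is a $c>0$ such that, for $n$ large, every estimator $\tilde f$ satisfies*
$$\sup_{\mathrm{TV}(f^0)\le V}\mathbb P\big(R(\tilde f)-R(f^0)\ge cr_n\big)\ge1/2 .$$

The proofs of Theorems 2.1 and 3.1 use only that $\psi$ is smooth with $\ddot\psi>0$, and that given $X_i$ the noise is centered and uniformly sub-exponential with variance $\ddot\psi(f^0(X_i))$. They thus also cover Poisson regression, and least squares with standard normal errors.

## 3 Asymptotic normality (without undersmoothing)

Let $\Phi$ be the standard normal distribution function, let $|E|$ be the Lebesgue measure of a set $E$, and put
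$$T_n(x):=\frac{\hat f(x)-f^0(x)}{\sqrt{r_n}\,\sigma(x)} .$$

**Theorem 3.1** *In the setting of Theorem 2.1 or Corollary 2.1,*
$$\int_{\mathbb T}\sup_t\big|\mathbb P(T_n(x)\le t)-\Phi(t)\big|\,dx\to0 .$$
*Moreover, $|\{x\in E:T_n(x)\le t\}|\to|E|\,\Phi(t)$ in probability, for every $t$ and every Borel set $E\subset\mathbb T$.*

On the set $E_\ell:=\{|m|\le\kappa^2v/\ell^3\}$ the limiting variance depends neither on $f^0$ nor on $p$. The intervals
$$\hat f(x)\pm\Phi^{-1}(1-\alpha/2)\,\frac{\kappa L^{d-1/2}}{n\lambda}$$
contain no unknown quantity, and asymptotically they cover $f^0(x)$ on a fraction $1-\alpha$ of $E_\ell$. If $m$ is bounded, then $E_\ell=\mathbb T$ for $\ell$ small enough.

These results have limits. Normality holds outside a set of points of vanishing measure, and we do not prove it at each prescribed point. The two theorems concern a fixed $f^0$, and we expect the convergence to be logarithmically slow. The case $d=2$ is not covered: the nonlinear terms in Subsection 5.3 carry a factor $L^{2-d}$, which is small only for $d\ge3$.

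## 4 Some tools needed for both theorems

We write $c,C$ for positive constants not depending on $n$, and "w.h.p." for "with probability tending to one". We identify $\mathbb T$ with the torus when using Fourier series. Let $\Gamma(K'):=\{k:|k|_\times\le K'\}$, and let $P_{K'}$ be the projection on these frequencies. For $\Omega\subset\Delta$ put $\rho(\Omega):=\int_\Omega\rho\,d\omega$.

**Lemma 4.1** *The maximizer $\alpha_*$ is unique and less than $1$. The weight $\rho$ is non-decreasing in $\max\omega$, and $c\le\rho\le C(1-\max\omega)^{2-d}$. Furthermore*
$$\rho(\max\omega\le\alpha)=d\alpha-1\quad(\alpha_*\le\alpha\le1),\qquad \rho(\omega\le\tau)\le(|\tau|_1-1)_+\quad(\tau\in[0,\infty)^d).\tag{4.1}$$

**Proof.** The number $\Lambda'(\alpha)/d$ is the volume of the section $\omega_1=\alpha$ of the convex set $\{\omega\in\Delta:\omega_1=\max\omega\}$. So $\Lambda'$ is log-concave by the Brunn–Minkowski inequality. It is continuous and vanishes at $1/d$ and at $1$.

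Any maximizer $\alpha_*$ is therefore interior, and $\Lambda'(\alpha_*)=d\Lambda(\alpha_*)/(d\alpha_*-1)$. This is the mean of $\Lambda'$ over $[1/d,\alpha_*]$. Hence $\Lambda'$ takes a larger value to the left of $\alpha_*$, and it is strictly decreasing on $[\alpha_*,1]$. Uniqueness, monotonicity and the identity in (4.1) follow. The bounds on $\rho$ follow from $\Lambda'(\alpha)=d(1-\alpha)^{d-2}/(d-2)!$ for $\alpha\ge1/2$.

For the inequality we may assume $\tau\in[0,1]^d$ and $|\tau|_1>1$. Let $\alpha$ be the smallest number $\ge\alpha_*$ for which $\tau':=(\tau_i\wedge\alpha)_i$ has $|\tau'|_1\ge1$. We claim that $\rho(\omega\le\tau')\le|\tau'|_1-1$.

If $\alpha>\alpha_*$, both sides vanish. If $\alpha=\alpha_*$, then $\rho=(d\alpha_*-1)/\Lambda(\alpha_*)$ on $\{\omega\le\tau'\}$. The Minkowski average of the $d!$ permuted copies of this set lies in $\{\max\omega\le|\tau'|_1/d\}$. So its volume is at most $\Lambda(|\tau'|_1/d)$, and the claim follows from the definition of $\alpha_*$.

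The rest of $\{\omega\le\tau\}$ is covered by the sets $\{\alpha<\omega_i=\max\omega\le\tau_i\}$. By symmetry these have $\rho$-mass $(\tau_i-\alpha)_+$, and these masses add up to $|\tau|_1-|\tau'|_1$. $\square$

Let $M_b:=b^{3/2}/\kappa$. Since $\int_0^\infty(1+y^2)^{-2}dy=\int_0^\infty y^2(1+y^2)^{-2}dy=\pi/4$, we have
$$2^d\!\iint a_b^2\,dy\,d\omega=2^d\!\iint a_b(1-a_b)\,dy\,d\omega=b,\qquad 2^d(2\pi)^{2d}\!\int_0^\infty y^2a_b^2\,dy=2M_b^2\rho(\omega).\tag{4.2}$$

**Lemma 4.2** *We have $\#\Gamma(K')\le CK'\log^{d-1}K'$ for $K'\ge2$. Fix $A\ge1$. For fixed $k_0$, all but $o(nr_n)$ of the $k\in\Gamma(AK)$ have $\min_i|k_i|>k_0$. For $\phi$ bounded and a.e. continuous,*
$$\frac1{nr_n}\sum_{k\in\Gamma(AK)}\phi(k)\to2^d\int_\Delta\int_0^A\phi\,dy\,d\omega.\tag{4.3}$$
*Finally, with $C$ depending only on $d$,*
$$\sum_{k\notin\Gamma(AK)}a_b^2(k)\le Cb^{3/2}A^{-1/4}\,nr_n.\tag{4.4}$$

**Proof.** The first bound follows by induction on $d$. Applied in dimension $d-1$, it gives the second statement. For frequencies with all coordinates large we may replace the sum by an integral. The substitution $|k_i|=(Ky)^{\omega_i}$ has Jacobian $K\log^{d-1}(Ky)$, which gives (4.3).

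For (4.4), consider the $k$ with $K'<|k|_\times\le eK'$, all $|k_i|\ge2$, and $|k_1|$ largest. At most $CK'$ of them share given values $s_i=\lfloor\log|k_i|\rfloor$, $i\ge2$. For these, Lemma 4.1 gives
$$\rho(\omega_k)\le C\Big(\frac{\log K'}{1+s_2+\dots+s_d}\Big)^{d-2}.$$
So the sum of $\rho(\omega_k)$ over the shell is at most $CK'\log^{d-1}K'$. Now use $a_b^2\le a_b^{3/4}\le Cb^{3/2}y^{-3/2}\rho$ and sum over $K'=AKe^j$, $j\ge0$. The same estimate shows that the series defining $U$ converges absolutely. $\square$

For $x\in[-\frac12,\frac12]^d$ with non-zero coordinates we write
$$t_i:=\log(1/|x_i|),\qquad u:=|t|_1-\log K,\qquad w(u):=(1+|u|)^{d-1}(1\wedge e^u).$$

**Lemma 4.3** *For integers $S\ge0$,*
$$\sum_{s\in\mathbb N_0^d,\ |s|_1=S}\ \prod_ie^{-(s_i-t_i)_+}\le Cw(|t|_1-S).\tag{4.5}$$
*Let $\phi$ be smooth with compact support in $(0,\infty)\times\operatorname{int}\Delta$. The sum of $\phi(k)e_k(x)$ over the block $\{e^{s_i}\le|k_i|<e^{s_i+1}\ \forall i\}$ has modulus at most $CK\prod_ie^{-(s_i-t_i)_+}$. The sum over all $k$ has modulus at most $CKw(u)$.*

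**Proof.** Put $u':=|t|_1-S$ and $j(s):=\sum_i(s_i-t_i)_+$. Then $j(s)\ge(-u')_+$ and $|s-t|_1=2j(s)+u'$. At most $C(1+j+|u'|)^{d-1}$ vectors $s$ have $j(s)\le j$. This proves (4.5).

The mixed derivatives of $\phi(k)$ with respect to the variables $\log|k_i|$ are bounded. Summation by parts in each variable bounds the sum over a block by $C\prod_i\min(e^{s_i},1/|x_i|)$. Only blocks with $|s|_1=\log K+\mathcal O(1)$ contribute. $\square$

Let $Q_n$ be the empirical distribution of the $X_i$, and $Q$ their law.

**Lemma 4.4** *Let $(X_i,A_i)$ be i.i.d. with $\mathbb E(e^{|A_i|/C_0}|X_i)\le2$, and let $\Xi(h):=\frac1n\sum_i\big(A_ih(X_i)-\mathbb EA_ih(X_i)\big)$. For a given sequence $K'\in[n^{1/4},n^{1/2}]$, w.h.p.*
$$\|P_{K'}\Xi\|_\infty\le C\sqrt{\frac{K'L^d}n},\qquad|\Xi(h-P_{K'}h)|\le C\sqrt{\frac{L^d}{K'n}}\,\mathrm{TV}(h)\quad\forall h,\tag{4.6}$$
*where $C$ depends only on $d$, $C_0$ and $\|p\|_\infty$. For a fixed bounded function $a$, w.h.p.*
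$$|(Q_n-Q)(ahh')|\le n^{-1/5}\|h\|\|h'\|+n^{-7/10}\mathrm{TV}(h)\mathrm{TV}(h')\quad\forall h,h'.\tag{4.7}$$

**Proof.** The kernel of $P_{K'}$ has squared $L_2$-norm and sup-norm equal to $\#\Gamma(K')$. Bernstein's inequality and a union bound over a grid of mesh $n^{-3}$ give the first bound.

For the second it suffices to take $h=1\{\cdot\ge x\}$, $x\in\mathbb T$. The Fourier coefficients of the indicator of a box have modulus at most $1/|k|_\times$. Hence $\|h-P_{K'}h\|^2\le CL^{d-1}/K'$ and $\|h-P_{K'}h\|_\infty\le CL^d$. Apply Bernstein's inequality for $x$ in the same grid. Rounding $x$ to the grid costs $\mathcal O(L/n)$, because w.h.p. $\max_i|A_i|\le CL$ and no slab of the grid contains two design points.

Products of orthant indicators are orthant indicators, so $\mathrm{TV}(hh')\le\mathrm{TV}(h)\mathrm{TV}(h')$. Take $A_i=a(X_i)$ and $K'=\sqrt n$, and use $|\Xi(P_{K'}(hh'))|\le\|P_{K'}\Xi\|_\infty\|h\|\|h'\|$. This gives (4.7). $\square$

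From now on $\xi(h):=\frac1n\sum_i\epsilon_ih(X_i)$. For a fixed $A\ge1$ we abbreviate $\Gamma:=\Gamma(AK)$, $N:=\#\Gamma$ and $P:=P_{AK}$. By (4.6), w.h.p.
$$|\xi(h-Ph)|\le CA^{-1/2}r_n\mathrm{TV}(h)\quad\forall h.\tag{4.8}$$
For non-random real multipliers $\phi(x,k)$, even in $k$, put $[\phi](x):=\sum_{k\in\Gamma}\phi(x,k)\zeta_ke_k(x)$. The $\zeta_k$ are uncorrelated with variance $1/n$. So for $n$ large,
$$\mathbb E\|[\phi]\|^2\le CAr_n\int\max_k\phi^2(x,k)\,dx.\tag{4.9}$$
The truncated smoother and its residual are
$$U_A:=[a_b/\sqrt v],\qquad S_A:=[\sqrt v(1-a_b)],\qquad\text{with } b=b(x).$$
Since $b^{3/2}=\kappa\sqrt v\,m_\ell$ is integrable, (4.4) gives
$$\mathbb E\|U-U_A\|^2\le CA^{-1/4}r_n.\tag{4.10}$$
The constants in (4.8)–(4.10) do not depend on $A$.

**Lemma 4.5**

*(a) $\|P\xi-vU_A-S_A\|^2=o_{\mathbb P}(r_n)$.*

*(b) On an enlarged probability space there are variables $W_k$, distributed as the Fourier coefficients of real Gaussian white noise with $\mathbb E|W_k|^2=1/n$, such that $\sum_{k\in\Gamma}|\zeta_k-W_k|^2=o_{\mathbb P}(r_n)$.*

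*(c) Both $r_n^{-1}\int vU_A^2$ and $r_n^{-1}\int U_AS_A$ converge in probability to constants. These constants tend to $\int b\,dx$ as $A\to\infty$.*

**Proof.** (a) We have $vU_A+S_A=\sqrt v\,[1]$. Let $\mathcal D$ be the kernel of $P$, and let $v_j$ be the Fourier coefficients of $\sqrt v$. The expected squared norm equals
$$\frac1n\iint\mathcal D^2(x-x')\big(\sqrt{v(x)}-\sqrt{v(x')}\big)^2dx\,dx'=\frac1n\sum_j|v_j|^2\,\#\big(\Gamma\triangle(\Gamma+j)\big).$$
The cardinality is at most $2N$, and for fixed $j$ it is $o(N)$ by Lemma 4.2. Apply dominated convergence.

(b) We use Yurinskii's coupling (Pollard [2002], Chapter 10). Consider a sum of independent centered vectors in $\mathbb R^N$ whose third absolute moments add up to $\beta$. It can be coupled with a Gaussian vector of the same covariance so that their distance exceeds $3\delta$ with probability at most $CB(1+|\log B|/N)$, where $B=\beta N\delta^{-3}$. For the real coordinates of $(\sqrt n\zeta_k)_{k\in\Gamma}$ we have $\beta\le CN^{3/2}n^{-1/2}$. With $\delta=\sqrt N/L$ we get $B\le CNL^3n^{-1/2}\to0$.

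(c) The two integrals are $\int[a_b]^2$ and $\int[a_b][1-a_b]$. Their means behave as stated, by (4.2), (4.3) and monotone convergence. Next, note that
$$|a_b-a_{b'}|\le1\wedge|\log(b/b')|.\tag{4.11}$$
By (4.9) it therefore suffices to prove concentration when $b(x)$ takes finitely many values. Then (b) allows us to replace $\zeta$ by $W$. We obtain quadratic forms in $N$ standard Gaussian variables with operator norm $\mathcal O(1/n)$. Their variance is $\mathcal O(N/n^2)=o(r_n^2)$. $\square$

## 5 Proof of Theorem 2.1

### 5.1 A decomposition of the objective

The error $\hat h:=\hat f-f^0$ minimizes
$$J(h):=R_n(f^0+h)-R_n(f^0)+\lambda\mathrm{TV}(f^0+h)=Q_n{\rm rem}(h)-\xi(h)+\lambda\mathrm{TV}(f^0+h),$$
where ${\rm rem}(h):=\psi(f^0+h)-\psi(f^0)-\dot\psi(f^0)h$.

Let $D^*:=(-1)^dD$. If $\mathcal Z$ is smooth and vanishes near the faces $\{x_i=1\}$, then $\int\mathcal Z\,d\mu_h=\int hD^*\mathcal Z\,dx$ by Fubini's theorem. With $g:=P\xi-D^*\mathcal Z$ we therefore have the identity
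$$J(h)=\mathcal E(h)+\mathcal G(h)-\frac12\int\frac{g^2}v-\xi(h-Ph),\tag{5.1}$$
where
$$\mathcal E(h):=Q_n{\rm rem}(h)-\int gh+\frac12\int\frac{g^2}v,\qquad\mathcal G(h):=\lambda\mathrm{TV}(f^0+h)-\int\mathcal Z\,d\mu_h .$$
The term $\mathcal E$ behaves like the squared distance to $g/v$. We will choose $\mathcal Z$ such that $g/v$ is close to $U$ and $\mathcal G$ has a near-minimizer close to $U$.

Call a random function $g$ *admissible* if it is a sum of a fixed number of products $\chi G$. Here $\chi$ is a fixed smooth function, and $G$ is a real trigonometric polynomial with frequencies in $\Gamma$ and $\|G\|^2=\mathcal O_{\mathbb P}(r_n)$.

**Lemma 5.1** *For each $T>0$ there are constants $c_T,C_T>0$, not depending on $A$ or $g$, such that for admissible $g$, uniformly over $\mathrm{TV}(h)\le T$,*
$$c_T\|h-g/v\|^2-o_{\mathbb P}(r_n)\le\mathcal E(h)\le C_T\|h-g/v\|^2+o_{\mathbb P}(r_n).$$

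**Proof of Lemma 5.1.** For $G$ as above, $\|G\|_\infty\le\sqrt N\|G\|$. Its derivatives of order at most one in each variable have norm at most $CK\|G\|$. The $L_1$-norms of such derivatives bound the total variation of a smooth function: apply $|\phi(0)|\le\int_0^1(|\phi|+|\phi'|)$ in each variable. Thus $\|g\|_\infty=o_{\mathbb P}(1)$ and $\mathrm{TV}(g)=\mathcal O_{\mathbb P}(\sqrt L)$.

Put $\tilde h:=g/v$, and note that $\|h\|_\infty\le T$. A Taylor expansion around $\tilde h$ gives, pointwise,
$${\rm rem}(h)-\frac vp\Big(\tilde hh-\frac{\tilde h^2}2\Big)=\frac12\ddot\psi(\bar f)(h-\tilde h)^2+\mathcal O\big(\tilde h^2|h-\tilde h|+|\tilde h|^3\big),$$
with a bounded intermediate value $\bar f$. The right hand side lies between $c(h-\tilde h)^2-o_{\mathbb P}(1)\tilde h^2$ and $C(h-\tilde h)^2+o_{\mathbb P}(1)\tilde h^2$.

Integrate with respect to $Q_n$. Apart from ${\rm rem}(h)$, every term is a fixed bounded function times $h^2$, $gh$ or $g^2$. By (4.7), replacing $Q_n$ by $Q$ in these terms costs $o_{\mathbb P}(1)(\|h-\tilde h\|^2+r_n)$. $\square$

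**Lemma 5.2** *We have $\mathrm{TV}(\hat h)=\mathcal O_{\mathbb P}(1)$ and $\|\hat h\|^2=\mathcal O_{\mathbb P}(r_n)$.*

**Proof of Lemma 5.2.** Take $\mathcal Z=0$, and take $A$ so large that the bound in (4.8) is w.h.p. at most $\lambda\mathrm{TV}(h)/2$. Then $\mathbb E\int g^2/v\le Cr_n$. Uniformly over $\mathrm{TV}(h)\le T$,
$$J(h)-J(0)\ge c_T\|h-g/v\|^2+\frac\lambda2\mathrm{TV}(h)-2\lambda\mathrm{TV}(f^0)-\frac12\int\frac{g^2}v-o_{\mathbb P}(r_n).$$
For $T$ large, with probability close to one, this is positive whenever $\mathrm{TV}(h)=T$. By convexity $J\le J(0)$ on the segment from $0$ to $\hat h$, so that $\mathrm{TV}(\hat h)<T$. Inserting $h=\hat h$ gives the second statement. $\square$

### 5.2 Two approximations in the Gaussian model

In this subsection and the next two, $b>0$ and $A\ge1$ are fixed numbers and $M:=M_b$. Let
$$F:=\sum_{k\in\Gamma}a_b(k)W_ke_k,\qquad S:=\sum_{k\in\Gamma}(1-a_b(k))W_ke_k .$$
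The variation of $F$ is of order $\sqrt L$. The first lemma shows that a perturbation that is small in $L_2$ brings it down to $M$.

**Lemma 5.3** *Let $B\subset\mathbb T$ be a half-open cube, $|m_0|\le M$ and $\delta>0$. There are random functions $h$ such that*
$$\|h-1_BF\|^2\le\delta r_n\ \text{ w.h.p.},\qquad\|\mu_h+m_01_B\,dx\|\le M|B|+o_{\mathbb P}(1).$$

**Lemma 5.4** *Let $\delta>0$. There are $c>0$ and random real trigonometric polynomials $Z$, with frequencies in $\Gamma\cap\{\min_i|k_i|\ge n^c\}$, such that*
$$\|D^*Z-S\|^2\le\delta r_n\ \text{ w.h.p.},\qquad\|Z\|_\infty\le\kappa r_n/\sqrt b .$$

The two bounds match: $M\cdot\kappa/\sqrt b=b$, which is the limit of $\mathbb E\int FS/r_n$ as first $n$ and then $A$ tend to infinity.

Both proofs use the following consequences of (4.3). For $\phi$ bounded and a.e. continuous, Chebyshev's inequality gives
$$r_n^{-1}\Big\|\sum_{k\in\Gamma}\phi(k)W_ke_k\Big\|^2\to2^d\int_\Delta\int_0^A\phi^2\,dy\,d\omega\quad\text{in probability}.\tag{5.2}$$
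For a polytope $\Omega\subset\Delta$, (4.2) and $K^2r_n=L$ give
$$\lim_{n\to\infty}\frac1L{\rm Var}\Big(\frac1M\sum_{k\in\Gamma:\ \omega_k\in\Omega}a_b(k)W_k\,De_k(x)\Big)\le2\rho(\Omega).\tag{5.3}$$
The inequality is strict when $\rho(\Omega)>0$, because $A<\infty$.

### 5.3 Proof of Lemma 5.3

*Step 1: independent components.* Let $\eta>0$ be small, $\Delta_\eta:=\{\omega\in\Delta:\min\omega\ge\eta\}$, $\bar\rho:=\max_{\Delta_\eta}\rho$ and $z_0:=1\wedge(4\bar\rho)^{-1}$. Up to a null set, partition $\Delta_\eta$ into finitely many open polytopes $\Omega_j$ of sup-norm diameter at most $\eta':=\eta z_0/(2d)$.

Choose non-zero smooth functions $\phi_j$, with compact support in $(0,A)\times\Omega_j$, such that $0\le\phi_j\le(1-\eta)a_b$. Put
$$F_j:=\sum_k\phi_j(k)W_ke_k,\qquad\tilde F:=\sum_jF_j,\qquad G_j:=DF_j/M,\qquad G:=\sum_jG_j .$$
By (5.2), we can choose $\eta$ and then the $\phi_j$ so that $\|\tilde F-F\|^2\le\delta r_n/4$ w.h.p. Constants may depend on these choices from here on.

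The $G_j$ are independent stationary Gaussian fields. Let $\gamma_j(x):=\mathbb EG_j(0)G_j(x)$ and $\bar\gamma_j:=\gamma_j/\gamma_j(0)$. Then $\gamma_j(0)\asymp L$. Since $K^3/n=L^{2-d}$, Lemma 4.3 applied to $y^2\phi_j^2$ gives
$$\sum_j|\gamma_j(x)|\le CL^{2-d}w(u).\tag{5.4}$$

*Step 2: positive densities.* Let $\theta:=1-\eta$. Let $\pi_j$ be the density of $\mathcal N(\gamma_j(0),\eta\gamma_j(0))$ with respect to $\mathcal N(0,\gamma_j(0))$. Define
$$\nu^\pm:=\prod_j\pi_j(\pm G_j)\ge0,\qquad H^\pm:=\nu^\pm-1\mp G .$$
Then $\mathbb E\nu^\pm(x)=1$ and $\mathbb E\nu^\pm(0)G(x)=\pm\sum_j\gamma_j(x)$. Moreover
$$\Psi(x):=\mathbb E\nu^\pm(0)\nu^\pm(x)=\prod_j\big(1-\theta^2\bar\gamma_j^2(x)\big)^{-1/2}\exp\Big[\frac{\gamma_j(x)}{1+\theta\bar\gamma_j(x)}\Big].\tag{5.5}$$
To check this, note that under $\mathcal N(z,1-\theta)$ the Hermite polynomial ${\rm He}_l$ has mean $\theta^{l/2}{\rm He}_l(z/\sqrt\theta)$. The $j$-th factor of $\Psi$ therefore equals $\sum_l(\theta\bar\gamma_j)^l\,{\rm He}_l^2\big(\sqrt{\gamma_j(0)/\theta}\big)/l!$, which Mehler's formula evaluates.

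Thus $H^\pm$ is centered and stationary, with covariance function $\Sigma:=\Psi-1-\sum_j\gamma_j$. For $n$ large we have $|\bar\gamma_j|\le1\wedge|\gamma_j|$. Then (5.5) gives
$$|\log\Psi|\le C\sum_j|\gamma_j|,\qquad\Big|\log\Psi-\sum_j\gamma_j\Big|\le C\sum_j\gamma_j^2 .$$
Using $|e^z-1-z|\le z^2(1\vee e^z)$ and (5.4), we obtain
$$|\Sigma(x)|\le CL^{4-2d}w^2(u)\,(1\vee\Psi(x)).\tag{5.6}$$

*Step 3: a bound for $\Psi$.* We show that for $n$ large,
$$\Psi(x)\le C\exp[(1-\eta/4)u_+].\tag{5.7}$$
We know that $\log\Psi\le CL^{2-d}w(u)$. As $d\ge3$, this is at most $C+u_+/2$ when $u\le c_1L$, for a small constant $c_1>0$.

For $u>c_1L$ it suffices to prove $\log\Psi\le(1-\eta/2)u+o(L)$ uniformly. By compactness we may consider a sequence $x=x_n$ with $1\wedge(t_i/L)\to\tau_i$ for all $i$. Put $z:=(|\tau|_1-1)_+$. Then $z\le\liminf u/L$, so it is enough to show
$$\limsup L^{-1}\log\Psi(x)\le(1-\eta/2)z.\tag{5.8}$$

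By Lemma 4.3, the blocks with $s_i>t_i+\sqrt L$ for some $i$ contribute $\mathcal O(Le^{-\sqrt L})$ to $\gamma_j(x)$. In the other blocks, the contributing frequencies have $\omega_k\le\tau+o(1)$. We bound these terms by their absolute values and use (5.3). This gives
$$\limsup L^{-1}|\gamma_j(x)|\le2\rho(\Omega_j\cap\{\omega\le\tau\}),\qquad\lim L^{-1}\gamma_j(0)\le2(1-\eta)^2\rho(\Omega_j).$$
The prefactors in (5.5) are bounded, and the $j$-th exponent is at most $\min\{|\gamma_j(x)|,\gamma_j(0)/(1+\theta)\}$.

Suppose $z\le z_0$. The set $\{\omega\le\tau\}$ has volume at most $z^{d-1}$. So the left hand side of (5.8) is at most $2\bar\rho z^{d-1}\le z/2$.

Suppose $z>z_0$. Only the cells $\Omega_j$ that meet $\{\omega\le\tau\}$ contribute, and they lie in $\{\omega_i\le\tau_i+\eta'\ \forall i\}$. By (4.1), the left hand side of (5.8) is at most
$$\frac{2(1-\eta)^2}{2-\eta}(z+d\eta')\le(1-\eta)(1+\eta/2)z\le(1-\eta/2)z .$$
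This proves (5.8), and hence (5.7).

*Step 4: the spectrum of $H^\pm$.* The Fourier coefficients $\Sigma_k$ of $\Sigma$ are non-negative. Let $K'=Ke^j\ge1$, with $j$ real. The set $\Gamma(K')$ is covered by the boxes $\{|k_i|\le e^{s_i}\ \forall i\}$ with $s\in\mathbb N_0^d$ and $|s|_1=\lceil\log K'\rceil+d$.

For each box take the product of the Fejér kernels of orders $2\lceil e^{s_i}\rceil$. Its coefficients are non-negative, and they are at least $2^{-d}$ on the box. Its value at $x$ is at most $CK'\prod_ie^{-(s_i-t_i)_+}$. By (4.5),
$$\sum_{k\in\Gamma(K')}\Sigma_k\le CK'\int w(u-j)|\Sigma(x)|\,dx .$$
Under Lebesgue measure, $u$ has a density bounded by $CK^{-1}L^{d-1}(1+|u|)^{d-1}e^{-u}$. Also $w(u-j)\le(1+|j|)^{d-1}(1+|u|)^{d-1}$. After inserting (5.6) and (5.7), the integrand decays exponentially in $|u|$. Hence
$$\sum_{k\in\Gamma(Ke^j)}\Sigma_k\le CL^{3-d}e^j(1+|j|)^{d-1}.\tag{5.9}$$

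Split $H^\pm=H^\pm_{\rm lo}+H^\pm_{\rm hi}$, where $H^\pm_{\rm lo}:=P_{K/\sqrt L}H^\pm$. Let $\delta_n:=L^{5/2-d}(\log L)^{d-1}$, which tends to zero. We apply (5.9) with $j=-\frac12\log L$, and then sum it over the shells above this level. For all boxes $B'\subset\mathbb T$ this gives
$$\mathbb E\|H^\pm_{\rm lo}\|^2\le C\delta_n,\qquad\mathbb E\Big(\int_{B'}H^\pm_{\rm hi}\Big)^2\le\sum_{|k|_\times>K/\sqrt L}\frac{\Sigma_k}{|k|_\times^2}\le C\delta_nr_n.\tag{5.10}$$

*Step 5: the function $h$.* Let $M^\pm:=(M\pm m_0)/2\ge0$ and
$$h(x):=1_B(x)\tilde F(x)+\int_{B\cap[0,x]}\big(M^+H^+_{\rm hi}-M^-H^-_{\rm hi}\big).$$
By (5.10), the second term has squared norm $o_{\mathbb P}(r_n)$. This proves the first claim.

The measure of $1_B\tilde F$ has density $MG$ on $B$. It also has components on the proper faces of $B$, whose densities are, up to sign, derivatives of $\tilde F$ in fewer than $d$ variables. All frequencies of $\tilde F$ have $\min_i|k_i|\ge n^c$. So these densities have variance $\mathcal O(Ln^{-2c})$, and the faces carry variation $o_{\mathbb P}(1)$. Apart from them, $\mu_h+m_01_Bdx$ has density
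$$1_B\big(M^+\nu^+-M^-\nu^--M^+H^+_{\rm lo}+M^-H^-_{\rm lo}\big).$$
The last two terms have $L_1$-norm $o_{\mathbb P}(1)$. Finally, $\nu^\pm\ge0$ and
$$\int_B\nu^\pm=|B|\pm\int_BG+\int_BH^\pm=|B|+o_{\mathbb P}(1).$$
Here we used (5.10), and the fact that $M\int_BG$ is an alternating sum of $2^d$ values of $\tilde F$. As $M^++M^-=M$, the second claim follows. $\square$

### 5.4 Proof of Lemma 5.4

Let $\eta>0$ be small. Choose $\alpha_*=\alpha_0<\dots<\alpha_{j_1}=1-\eta$ such that the numbers $\rho_j:=d/\Lambda'(\alpha_j)$ satisfy $\rho_{j+1}\le(1+\eta)\rho_j$ for $j<j_1$. Put $\rho_{j_1+1}:=\infty$.

Let $G_j$ now denote the part of $DF/M$ with frequencies satisfying $y_k\ge\eta$, $\min\omega_k\ge\eta$ and $\max\omega_k\le\alpha_j$. Define
$$Z^0:=\frac\kappa{2IK^2\sqrt b}\sum_{j=0}^{j_1}\big(\rho_j^{-2/3}-\rho_{j+1}^{-2/3}\big)G_j .$$
Consider a retained frequency $k$, and let $j$ be the smallest index with $\max\omega_k\le\alpha_j$. Since $(2\pi)^{2d}\kappa^2/(2I)=(2^{d-2}\pi I)^2$, the $k$-th coefficient of $D^*Z^0$ is
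$$(\rho(\omega_k)/\rho_j)^{2/3}\,(1-a_b(k))\,W_k .$$
The first factor lies in $[1-\eta,1]$. By (5.2) and Lemma 4.2, $\|D^*Z^0-S\|^2\le\delta r_n/4$ w.h.p. when $\eta$ is small enough.

The field $Z^0$ has a few peaks that are too high, and we now remove them. View the $G_j$ and $Z^0$ as linear functions of the standard Gaussian vector ${\bf w}\in\mathbb R^N$ of real coordinates of $(\sqrt nW_k)_{k\in\Gamma}$. Consider the closed convex set
$$\mathcal C:=\big\{{\bf w}:\ \|G_j\|_\infty\le2(d\alpha_j-1)L\ \ \forall j\big\}.$$
On $\mathcal C$, (4.1) and summation by parts give
$$\|Z^0\|_\infty\le\frac{\kappa r_n}{I\sqrt b}\sum_j\big(\rho_j^{-2/3}-\rho_{j+1}^{-2/3}\big)\rho(\max\omega\le\alpha_j)\le\frac{\kappa r_n}{I\sqrt b}\int_\Delta\rho^{1/3}d\omega=\frac{\kappa r_n}{\sqrt b}.$$

The polynomial $G_j$ has degree at most $(AK)^{\alpha_j}$ in each variable. Take a regular grid with $\lceil L(AK)^{\alpha_j}\rceil^d=e^{(d\alpha_j+o(1))L}$ points. By Bernstein's inequality for trigonometric polynomials, $\|G_j\|_\infty$ is at most $1+C/L$ times the maximum over this grid.

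By the strict inequality in (5.3), $\lim{\rm Var}(G_j(x))/L<2(d\alpha_j-1)$. So there is a $c>0$ such that, at each grid point and for $n$ large,
$$\mathbb P\Big(|G_j(x)|>\frac{2(d\alpha_j-1)L}{1+C/L}\Big)\le e^{-(d\alpha_j-1+c)L}.$$
The sum of these probabilities over all $j$ and all grid points is at most $e^{(1-c+o(1))L}\le K/2$. Šidák's inequality states that the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. Hence $\mathbb P({\bf w}\in\mathcal C)\ge e^{-K}$.

Gaussian concentration gives $\mathbb P({\bf w}\in\mathcal C)\,\mathbb P({\rm dist}({\bf w},\mathcal C)\ge z)\le e^{-z^2/4}$. Therefore ${\rm dist}^2({\bf w},\mathcal C)=\mathcal O_{\mathbb P}(K)$.

Let $Z$ be $Z^0$ evaluated at the projection of ${\bf w}$ on $\mathcal C$. It satisfies the required sup-norm bound, and $\|D^*(Z-Z^0)\|^2=\mathcal O_{\mathbb P}(K/n)=o_{\mathbb P}(r_n)$. Its frequencies have $|k_i|\ge(\eta K)^\eta$ for all $i$. $\square$

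### 5.5 Finalizing the proof

By Lemma 5.2 it suffices to argue on the event $\mathrm{TV}(\hat h)\le T$, for an arbitrary fixed $T>1+2\int|m|+\kappa^2\ell^{-3}\int v$. Fix $\delta\in(0,1)$. Choose $A$ so large that:

- the bound in (4.8) is at most $\delta r_n$ for $\mathrm{TV}(h)\le T$;
- the bound in (4.10) is at most $\delta^2r_n$;
- both limits in Lemma 4.5(c) are within $\delta$ of $\int b$.

We then make three further choices, in the following order.

1. We partition $\mathbb T$ into equal dyadic cubes $B$. Let $\bar m,\bar v$ be the cube averages of $m,v$, and define $\bar\sigma,\bar b,\bar m_\ell$ from them by (2.1). As the partition gets finer, all five converge a.e., and $\bar m,\bar m_\ell$ also converge in $L_1$.
2. We take smooth functions $0\le\chi_B\le1$ with compact support in the interior of $B$, and put $\chi:=\sum_B\chi_B$. Since $\mu^{\rm sing}$ is singular, $\int(1-\chi)dx+\int\chi\,d|\mu^{\rm sing}|$ can be made arbitrarily close to zero.
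3. For each $B$ we apply Lemmas 5.3 and 5.4, with a fine accuracy, to the variables $W_k$ of Lemma 4.5(b). We use $b=\bar b_B$ and $m_0=\sqrt{\bar v_B}\,\bar m_B$, which is allowed because $M_{\bar b}=\sqrt{\bar v}\,\bar m_\ell$. This gives functions $h_B$ and $Z_B$.

We call a quantity *negligible* if, for every $\eta>0$, sufficiently fine choices make it at most $\eta$ in modulus, with probability at least $1-\eta$, for all large $n$. Define
$$h^*:=\sum_B\frac{h_B}{\sqrt{\bar v_B}},\qquad\mathcal Z:=\sum_B\sqrt{\bar v_B}\,\chi_BZ_B,\qquad g:=P\xi-D^*\mathcal Z .$$
A derivative of $Z_B$ in fewer than $d$ variables has norm at most $n^{-c}\|D^*Z_B\|$. By the product rule, $g$ is admissible and $\|D^*(\chi_BZ_B)-\chi_BD^*Z_B\|^2=o_{\mathbb P}(r_n)$.

Up to negligible errors in the norm $r_n^{-1/2}\|\cdot\|$, we thus have $h^*=[a_{\bar b}/\sqrt{\bar v}]$ and $D^*\mathcal Z=[\chi\sqrt{\bar v}(1-a_{\bar b})]$. By (4.9), (4.11) and Lemma 4.5(a),
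$$r_n^{-1/2}\big(\|h^*-U_A\|+\|D^*\mathcal Z-S_A\|+\|g/v-U_A\|\big)\quad\text{is negligible}.\tag{5.11}$$

By (2.1), we have $(\ell-\kappa/\sigma)(m_\ell-|m|)=0$ and $\kappa m_\ell/\sigma=b$. We can therefore write one number in two ways:
$$\Theta:=\ell\|\mu^{\rm sing}\|+\int(\ell m_\ell-b)\,dx=\ell\|\mu^{\rm sing}\|+\int(\ell-\kappa/\sigma)|m|\,dx .$$

*Upper bound for $\mathcal G(h^*)$.* Lemma 5.3 shows that $\mathrm{TV}(h^*)\le T$ w.h.p., and that
$$\mathrm{TV}(f^0+h^*)\le\|\mu^{\rm sing}\|+\int|m-\bar m|+\int\bar m_\ell+o_{\mathbb P}(1).$$
Furthermore $\int\mathcal Z\,d\mu_{h^*}=\int h^*D^*\mathcal Z$. By (5.11), this differs from $\int U_AS_A$ by a negligible multiple of $r_n$. Hence
$$\mathcal G(h^*)/r_n\le\Theta+\delta+\text{negligible}.\tag{5.12}$$

*Lower bound for $\mathcal G(\hat h)$.* By Lemma 5.4, $|\mathcal Z|\le r_nz$, where $z:=\chi\kappa/\bar\sigma$ is smooth and $z\le\ell\chi$. Therefore
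$$\mathcal G(\hat h)/r_n\ge\int(\ell-z)\,d|\mu_{\hat f}|+r_n^{-1}\int\mathcal Z\,d\mu^0-o_{\mathbb P}(1).$$

The second term on the right is negligible. Indeed, its singular part is at most $\ell\int\chi\,d|\mu^{\rm sing}|$ in modulus. For the other part, approximate $\chi_Bm$ in $L_1$ by a fixed trigonometric polynomial. The function $Z_B/r_n$ is bounded, and it is orthogonal to that polynomial for $n$ large.

For the first term, let $q$ be a fixed smooth function with $|q|\le\ell-z$ that vanishes near the faces $\{x_i=1\}$. By Lemma 5.2,
$$\int(\ell-z)\,d|\mu_{\hat f}|\ge\int q\,d\mu^0+\int\hat hD^*q=\int q\,d\mu^0+o_{\mathbb P}(1).$$
The supremum of $\int q\,d\mu^0$ over such $q$ is
$$\int(\ell-z)\,d|\mu^0|\ge\ell\|\mu^{\rm sing}\|-\ell\int\chi\,d|\mu^{\rm sing}|+\int(\ell-\kappa/\bar\sigma)|m|\,dx .$$
We conclude that
$$\mathcal G(\hat h)/r_n\ge\Theta-\text{negligible}.\tag{5.13}$$

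*Conclusion.* Insert (5.1) in the inequality $J(\hat h)\le J(h^*)$. Lemma 5.1 and (5.11)–(5.13) yield
$$c_T\|\hat h-g/v\|^2/r_n\le3\delta+\text{negligible}.\tag{5.14}$$
By Markov's inequality, $\|U-U_A\|^2\le\delta r_n$ with probability at least $1-\delta$. Since $c_T$ does not depend on $\delta$, (2.2) follows from (5.11) and (5.14).

The pointwise bounds in the proof of Lemma 5.1 can also be integrated with respect to $Q$. This gives
$$R(\hat f)-R(f^0)=Q\,{\rm rem}(\hat h)=\int g\hat h-\frac12\int\frac{g^2}v+\mathcal O\big(\|\hat h-g/v\|^2\big)+o_{\mathbb P}(r_n).$$
By (5.11) and the choice of $A$, the quantity $r_n^{-1}\int g^2/v$ is within $\delta$ plus a negligible term of $\int b$. Together with (5.14), this proves the first limit in (2.3).

The same bounds show that, in probability,
$$r_n^{-1}\min J\to\mathcal J(\ell):=\ell\|\mu^{\rm sing}\|+\int\Big((\ell-\kappa/\sigma)|m|-\frac b2\Big)dx .$$
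In both cases of (2.1), the integrand has derivative $m_\ell$ with respect to $\ell$. So $\mathcal J'(\ell)=\|\mu^{\rm sing}\|+\int m_\ell$. Using $\hat h$ as a competitor for the tuning parameter $\ell'r_n$, we find
$$\mathcal J(\ell')-\mathcal J(\ell)\le(\ell'-\ell)\mathrm{TV}(\hat f)+o_{\mathbb P}(1).$$
Letting $\ell'\downarrow\ell$ and $\ell'\uparrow\ell$ gives the second limit in (2.3). $\square$

### 5.6 Proofs of the corollaries

**Proof of Corollary 2.1.** The function $\mathcal J'$ is continuous and decreases from $\infty$ to $\mathrm{TV}(f^0)$. It is strictly decreasing wherever it exceeds $\mathrm{TV}(f^0)$. So $\ell$ exists and is unique.

By Lagrange duality, $\hat f$ is a penalized minimizer for some $\hat\lambda\ge0$, and $\mathrm{TV}(\hat f)=V$ if $\hat\lambda>0$. Let $\ell_1<\ell<\ell_2$. By (2.3), the penalized minimizer for $\ell_1r_n$ has variation above $V$ w.h.p., and the one for $\ell_2r_n$ has variation below $V$. The variation of a penalized minimizer is non-increasing in the tuning parameter. Hence $\ell_1\le\hat\lambda/r_n\le\ell_2$ w.h.p., and Theorem 2.1 applies. $\square$

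**Proof of Corollary 2.2.** The proof of Lemma 5.2 depends on $f^0$ only through a bound on $\mathrm{TV}(f^0)$. Since $R(\hat f)-R(f^0)\le C\|\hat h\|^2$, the upper bound follows.

For the lower bound, apply Lemma 5.3 with $b=A=1$, $B=\mathbb T$, $m_0=0$ and $\delta$ small. It shows that w.h.p. $F$ lies within distance $\sqrt{\delta r_n}$ of the set
$$\mathcal H:=\{h:\ \mathrm{TV}(h)\le M+1,\ \|h\|^2\le4r_n\}.$$
The field $F$ has at least $c_0nr_n$ independent real coordinates with variance at least $c_0/n$. For $\delta$ small, it therefore falls in any given ball of radius $2\sqrt{\delta r_n}$ with probability at most $e^{-c_0nr_n}$. So $\mathcal H$ contains at least $e^{c_0nr_n}/2$ points at mutual distance at least $\sqrt{\delta r_n}$.

Multiply these points by a small constant $c_1$. Their variation is then at most $V$, and the Kullback–Leibler divergences between the corresponding sample distributions are at most $Cc_1^2nr_n$. Fano's inequality shows that, for one of these $f^0$, we have $\|\dot\psi(\tilde f)-\dot\psi(f^0)\|^2\ge cr_n$ with probability at least $1/2$. Pinsker's inequality turns this into the bound on the excess risk. $\square$

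## 6 Proof of Theorem 3.1

Fix points $x,x'$ that differ in every coordinate. The variable $U_A(x)$ is a sum of $n$ i.i.d. centered terms. Its kernel has sup-norm and squared $L_2$-norm $\mathcal O(N)$. So the third absolute moments of the terms add up to $\mathcal O(N^2/n^2)=o(r_n^{3/2})$. By (4.2) and (4.3), ${\rm Var}(U_A(x))/r_n$ has a limit, and this limit tends to $b(x)/v(x)=\sigma^2(x)$ as $A\to\infty$.

Next,
$${\rm Cov}(U_A(x),U_A(x'))=\frac1{n\sqrt{v(x)v(x')}}\sum_{k\in\Gamma}a_{b(x)}(k)\,a_{b(x')}(k)\,e_k(x-x')=o(r_n).$$
To see this, approximate $a_{b(x)}a_{b(x')}1\{y\le A\}$ in $L_1$ by a smooth function with compact support in $(0,A)\times\operatorname{int}\Delta$. The approximation error is controlled by (4.3). For the smooth function, Lemma 4.3 bounds the sum by $\mathcal O(L^{d-1})$, since here $u=-\log K+\mathcal O(1)$.

Apply Lyapunov's central limit theorem, and then let $A\to\infty$ using (4.4). With $T_n^0:=U/(\sqrt{r_n}\sigma)$, the pair $(T^0_n(x),T^0_n(x'))$ converges in law to a pair of independent standard normal variables.

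Dominated convergence now gives the first statement of the theorem with $T_n^0$ in place of $T_n$. It also shows that $|\{x\in E:T^0_n(x)\le t\}|$ has mean tending to $|E|\Phi(t)$ and variance tending to zero.

Finally, since $\sigma\ge\kappa/\ell$, (2.2) implies that $\mathbb E\,|\{x:|T_n(x)-T_n^0(x)|>\eta\}|\to0$ for every $\eta>0$. As $\Phi$ is uniformly continuous, both statements carry over to $T_n$. $\square$
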